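\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,a4}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\one}{\mathbf 1}
\newcommand{\ds}{\delta_{\rm s}}
\newcommand{\df}{\delta_{\rm f}}
\newcommand{\tf}{\tau_{\rm f}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{On the speed of combustion fronts in random media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the equation $\partial_tu=\Delta u+a(x)f(u)$, where $f$ is an ignition nonlinearity and $a$ is a stationary ergodic coefficient, bounded away from zero and infinity. We ask whether these assumptions suffice for homogenization, and show that they do not, for any $f$ and in any dimension $d\ge3$. In our example planar fronts have no limiting speed in an open set of directions, and the ratio of their upper and lower speeds can be made arbitrarily large. Moreover, there is no smooth bounded initial set for which the rescaled solutions converge.
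\end{abstract}
\maketitle

\section{Introduction}

\subsection{Definitions and notations}
Our model is the standard one for a flame in a heterogeneous medium. Fix $\theta\in(0,1)$ and a Lipschitz function $f:[0,1]\to[0,\infty)$ which vanishes on $[0,\theta]\cup\{1\}$ and is positive on $(\theta,1)$. Such an $f$ is called an \emph{ignition nonlinearity}. An \emph{environment} is a random function $a:\R^d\to\R$, with law $P$, which has two properties:
\begin{itemize}
\item $P$ is stationary and ergodic under the translations of $\R^d$;
\item $1\le a\le\Lambda$ for a constant $\Lambda$, and $a$ is smooth, with deterministic bounds on its derivatives.
\end{itemize}
The temperature $u:[0,\infty)\times\R^d\to[0,1]$ solves
\begin{equation}\label{eq:rd}
\partial_tu=\Delta u+a(x)f(u).
\end{equation}

Fix also $\theta_1\in(\theta,1]$. The solution \emph{started from} an open set $A$ is the one with $u(0,\cdot)=\theta_1\one_A$. For $\varepsilon>0$ we put
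\[
u^\varepsilon(t,x)=u(t/\varepsilon,x/\varepsilon),\qquad\text{where $u$ is started from }A/\varepsilon .
\]
\emph{Homogenization} means that $u^\varepsilon$ has a deterministic limit as $\varepsilon\to0$. The expected limit is the indicator of a set whose boundary moves with a velocity $c^*(\nu)$ depending only on its normal $\nu$. In particular, the solution started from $\{x\cdot\nu<0\}$ should have a \emph{front speed}: $u(t,tx)$ should tend to $1$ if $x\cdot\nu<c^*(\nu)$, and to $0$ if $x\cdot\nu>c^*(\nu)$.

We write $e_1,\dots,e_d$ for the standard basis, $|\cdot|$ for the Euclidean norm and $B(x,r)$ for closed balls. Points of $\Z^d$ are called sites.

Front speeds are classical in periodic media, see \cite{Xin}. For stationary ergodic media in $d=1$ they were obtained by Nolen and Ryzhik \cite{NR}. For $d\le3$, Lin and Zlato\v s \cite{LZ}, building on \cite{Z17}, proved that compactly supported data spread with a deterministic shape, and that homogenization holds if the law of the medium is isotropic. Zhang and Zlato\v s \cite{ZZ} replaced isotropy by finite range of dependence, or by a quantitative approximation by media with this property. For KPP nonlinearities, stationarity and ergodicity are enough in all dimensions \cite{ZKPP}.

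\subsection{Main question}
The works \cite{LZ,ZZ} leave open whether stationarity and ergodicity are enough for ignition nonlinearities. To our knowledge, neither a proof nor a counterexample has been given in any dimension $d\ge2$. We show that for $d\ge3$ the answer is negative.

\begin{theorem}\label{thm:main}
Let $d\ge3$, let $f$ be any ignition nonlinearity, and let $J>1$. There are an environment $a$ and constants $c,p>0$ with the following properties.
\begin{itemize}
\item[(i)] Almost surely, for every unit vector $\nu$ such that
\begin{equation}\label{eq:cone}
\nu_d-|\nu_1|-|\nu_2|\ge\tfrac12,
\end{equation}
the solution started from $\{x\cdot\nu<0\}$ satisfies
\[
\limsup_{t\to\infty}\min_{c\le s\le Jc}u(t,ste_d)=1,\qquad
\liminf_{t\to\infty}\max_{c\le s\le Jc}u(t,ste_d)=0 .
\]
Hence there is no front speed in the direction $\nu$, deterministic or random.
\item[(ii)] For every nonempty bounded open set $A$ with $C^1$ boundary there is a deterministic nonempty open set $O_A\subset(0,\infty)\times\R^d$ such that almost surely
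\[
\limsup_{\varepsilon\to0}\,\inf_{O_A}u^\varepsilon=1,\qquad
\liminf_{\varepsilon\to0}\,\sup_{O_A}u^\varepsilon=0 .
\]
Furthermore, for every $\gamma>0$ and all small $\varepsilon$,
\[
P\Big(\inf_{O_A}u^\varepsilon\ge1-\gamma\Big)\ge p,\qquad
P\Big(\sup_{O_A}u^\varepsilon\le\gamma\Big)\ge p .
\]
Hence $u^\varepsilon$ does not converge in probability to a deterministic limit along any sequence $\varepsilon\to0$.
\end{itemize}
\end{theorem}

\begin{remark}
Up to a uniform random shift, $a$ is a translation equivariant function of i.i.d.\ variables indexed by $\Z^d$. Outside an event of probability $O(1/t)$, its value at a point is given by a function of the variables within distance $t$. So the assumption of finite range in \cite{ZZ} cannot be weakened to mixing under $\Z^d$. For $d=3$, the theorem also shows that the shape theorem of \cite{LZ} does not extend from point-like to macroscopic initial sets.
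\end{remark}

\begin{remark}
We do not decide the case $d=2$. Our construction needs two directions transversal to the motion of the front. It also needs curves that can pass each other and that Brownian motion does not hit.
\end{remark}

The proof follows the two steps by which Berger and Salvi \cite{BS} constructed a random walk among random conductances with no limiting speed. First, they use the heavy-tailed umbrellas of Bramson, Zeitouni and Zerner \cite{BZZ}. The longest umbrella prevails wherever several overlap, and at every scale a single one dominates with probability bounded below. Second, they choose coefficients of such high contrast that the dynamics must follow this discrete structure.

For fronts the second step needs a new mechanism, because a flame normally goes around a thin slow region. We build into $a$ a network of fuses, joined by gates that ignite only when \emph{both} of two inputs are burning. The ignition times then behave like the values of a min--max game, in which a thin slow umbrella does hold back the front. The game, and the two comparison functions that we use for it, are discrete versions of those in Ziliotto's counterexample for nonconvex Hamilton--Jacobi equations \cite{Zi}; see also \cite{FS,FFZ,GZ}. In that setting one is free to choose a nonconvex Hamiltonian, whereas here the game has to be produced by the single coefficient $a$. Media made of sources that fire at a threshold are familiar from the modelling of calcium waves \cite{KSPP}.

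Section \ref{sec:ign} collects the facts about ignition that we need. Section \ref{sec:umb} describes the umbrellas. In Section \ref{sec:env} we turn them into an environment and prove Theorem \ref{thm:main}.

\section{Conditions for ignition}\label{sec:ign}

Throughout, $d\ge3$ and $M$ is the Lipschitz constant of $f$, so that $f(u)\le Mu$. We denote by $(Z_s)$ Brownian motion with generator $\Delta$, and by $\bP_x$ its law when started at $x$. Recall that it hits $B(0,R)$ with probability $(R/|x|)^{d-2}$ if $|x|\ge R$.

Apart from the comparison principle and standard facts on Brownian motion, we use only the following classical result \cite[Section 6]{AW}.

\begin{lemma}[Aronson--Weinberger]\label{lem:AW}
For every $\beta\in(\theta,1)$ there is $R_1$ such that the solution of $\partial_tw=\Delta w+f(w)$ in $\R^d$ with $w(0,\cdot)=\beta\one_{B(0,R_1)}$ tends to $1$ locally uniformly as $t\to\infty$.
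\end{lemma}

The next lemma is the principle behind the gates. At a suitable distance, one hot ball cannot raise the temperature to $\theta$, but two can.

\begin{lemma}\label{lem:two}
There are $D>1$, $m\ge1$, $r_0>0$ and $\theta<\beta<\beta'<1$, with $\beta\le\theta_1$, such that
\[
\alpha:=D^{2-d}<\theta
\]
and, for all $|x|\le r_0$,
\begin{equation}\label{eq:two}
\beta'\,\bP_x\big(Z\text{ hits }B(De_1,1)\cup B(-De_1,1)\text{ by time }m\big)\ge\beta .
\end{equation}
\end{lemma}

\begin{proof}
For $D>1$ the function
\[
h(x)=\frac{|x-De_1|^{2-d}+|x+De_1|^{2-d}}{1+(2D-1)^{2-d}}
\]
is harmonic outside the two balls, is at most $1$ on their boundaries, and vanishes at infinity. So the probability of ever hitting their union from $0$ is at least $h(0)$, and $h(0)>D^{2-d}$. Taking $D$ slightly larger than $\theta^{-1/(d-2)}$, we get $D^{2-d}<\theta<h(0)$. Now choose $\beta$ close to $\theta$, $\beta'$ close to $1$ and $m$ large, so that \eqref{eq:two} is a strict inequality at $x=0$. By continuity it holds near $0$.
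\end{proof}

These constants are fixed from now on, and $R_1$ is given by Lemma \ref{lem:AW} for this $\beta$. We put $\mu=(\theta-\alpha)/6$ and choose $c_0\in(0,1]$ with
\begin{equation}\label{eq:c0}
\bP_0\Big(\max_{s\le c_0}|Z_s|\ge\tfrac{D-1}2\Big)\le\mu .
\end{equation}
We also need a local form of Lemma \ref{lem:AW}.

\begin{lemma}\label{lem:local}
There are $R_2\ge2R_1$ and $t_1>0$ with the following property. If $0\le w\le1$ solves $\partial_tw=\Delta w+f(w)$ in $(0,\infty)\times B(0,R_2)$ and $w(0,\cdot)\ge\beta$ on $B(0,R_1)$, then $w\ge\beta'$ on $[t_1,\infty)\times B(0,2R_1)$.
\end{lemma}

\begin{proof}
Choose $t_1$ so that the solution in Lemma \ref{lem:AW} exceeds $\beta'$ on the compact set $[t_1,2t_1]\times B(0,2R_1)$. That solution is the increasing limit, as $R\to\infty$, of the solutions in $B(0,R)$ with zero boundary values. By Dini's theorem one of these, say for $R=R_2$, also exceeds $\beta'$ on the compact set. By comparison, so does $w$. Since $\beta'>\beta$, we can restart the argument at any time in $[t_1,2t_1]$. This covers $[2t_1,4t_1]$, and so on.
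\end{proof}

\section{Umbrellas}\label{sec:umb}

In this section we label every site as slow or fast. The rule is taken from \cite{BZZ} and \cite[Section 3]{BS}, except that our umbrellas have a single side, of thickness two.

\subsection{Slow and fast sites}
Let $L(z)$ and $I(z)$, $z\in\Z^d$, be independent random variables. Here $I(z)$ is uniform on $\{1,2\}$, and $P(L(z)>t)=t^{-d}$ for $t\ge1$. The \emph{umbrella} at $z$, of length $L(z)$ and type $I(z)$, is
\[
U_z=\big\{v\in\Z^d:\ \|v-z\|_\infty\le L(z),\ \ v_{I(z)}-z_{I(z)}\in\{0,1\}\big\}.
\]
For $y\in\R^d$ and $N\ge1$ let $Q(y,N)=\{v\in\Z^d:\|v-y\|_\infty\le N\}$.

\begin{lemma}\label{lem:count}
There is $C_0=C_0(d)$ such that for all $y$ and all $t\ge N\ge1$,
\[
\sum_zP\big(L(z)>t,\ U_z\cap Q(y,N)\ne\emptyset\big)\le C_0N/t .
\]
\end{lemma}

\begin{proof}
An umbrella of length $l>t$ and type $i$ can meet $Q(y,N)$ only if $|z_i-y_i|\le N+1$ and $\|z-y\|_\infty\le2l$. There are at most $CNl^{d-1}$ such sites $z$. Finally, $E[L(0)^{d-1};L(0)>t]=d/t$.
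\end{proof}

Every site $v$ lies in $U_v$. By the lemma it lies almost surely in only finitely many umbrellas, and their lengths are distinct. We call $v$ \emph{slow} if the longest umbrella containing it has type $1$, and \emph{fast} if it has type $2$.

Fix $\eta\in(0,1)$. We call the cube $Q(y,N)$
\begin{itemize}
\item \emph{slow} if, for some integer $i$ with $|i-y_1|\le\eta N$, all its sites with $v_1\in\{i,i+1\}$ are slow;
\item \emph{fast} if, for some integer $j$ with $|j-y_2|\le\eta N$, all its sites with $v_2\in\{j,j+1\}$ are fast.
\end{itemize}

\begin{prop}\label{prop:cubes}
There is $p=p(d,\eta)>0$ such that, for all $y$ and all $N\ge1/\eta$, the cube $Q(y,N)$ is slow with probability at least $p$, and fast with probability at least $p$. For any deterministic sequences $y_n\in\R^d$ and $N_n\to\infty$, almost surely infinitely many of the cubes $Q(y_n,N_n)$ are slow and infinitely many are fast.
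\end{prop}

\subsection{Proof of Proposition \ref{prop:cubes}}
By symmetry it suffices to consider slow cubes. Let $F(y,N)$ be the event that exactly one umbrella $U_z$ of length greater than $2N$ meets $Q(y,N)$, and that this umbrella has type $1$ and satisfies $\|z-y\|_\infty\le\eta N$. On this event $U_z$ contains all sites of the cube with $v_1\in\{z_1,z_1+1\}$, and it is the longest umbrella containing any of them. So the cube is slow.

Let $p_z$ be the probability that $L(z)>2N$ and $U_z$ meets the cube. Then $p_z\le1/2$, and $\sum_zp_z\le C_0/2$ by Lemma \ref{lem:count}. Hence $\prod_z(1-p_z)\ge e^{-C_0}$. At least $(\eta N)^d$ sites satisfy $\|z-y\|_\infty\le\eta N$, so by independence
\[
P(F(y,N))\ge(\eta N)^d\cdot\tfrac12(2N)^{-d}\cdot e^{-C_0}=:p .
\]

It follows that $F(y_n,N_n)$ occurs infinitely often with probability at least $p$. This is a tail event: $F(y_n,N_n)$ concerns only umbrellas longer than $2N_n$, so changing finitely many umbrellas affects only finitely many $n$. Kolmogorov's zero--one law completes the proof. \qed

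\section{The environment}\label{sec:env}

We now attach a connected fuse $K_v$ to each site $v$. The four sites
\[
v^{s,\pm}=v-e_d+se_2\pm e_1,\qquad s\in\{-1,1\},
\]
are the \emph{inputs} of $v$. The aim is that the ignition times of the fuses should roughly obey
\begin{equation}\label{eq:game}
T(v)=\text{delay}(v)+\min_s\max_\pm T(v^{s,\pm}),
\end{equation}
with a much longer delay at slow sites than at fast ones. Formula \eqref{eq:game} is only a guide. What we prove and use are the one-sided statements in Propositions \ref{prop:burn} and \ref{prop:wait}.

\subsection{Gates and fuses}
Let $\rho=1/8$. Each site $v$ \emph{owns} two gates $(v,s)$, $s=\pm1$, and the gate $(v,s)$ has the two inputs $v^{s,\pm}$. Its \emph{cell} is the ball $B(g,\rho)$ with centre $g=v+se_d/4$. All cells are disjoint. We mark three \emph{terminals} on the boundary of each cell. The point $g+\rho e_2$ is assigned to the owner $v$, and $g\pm\rho e_1$ is assigned to the input $v^{s,\pm}$. Each site is thus assigned six terminals, which are distinct modulo $\Z^d$.

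Choose a connected finite union of segments $\Gamma$ which meets the cells exactly in the six terminals of the site $0$, and whose translates $v+\Gamma$, $v\in\Z^d$, are pairwise disjoint. To obtain it, attach a short outward radial segment to each of the six terminals. Join the free ends by a polygonal path in the complement of the cells, which is open and connected. Then move the intermediate vertices into general position. Only finitely many translates are in question, and segments in general position do not meet when $d\ge3$.

The gates of $v$ have a \emph{size} $\delta_v$, equal to $\ds$ if $v$ is slow and to $\df$ if $v$ is fast. Here $\df<\ds<\rho/(4(D+1))$ will be chosen below. A gate of size $\delta$ and centre $g$ consists of three \emph{pieces}:
\[
G_0=[g,\,g+\rho e_2],\qquad
G_\pm=B(g\pm D\delta e_1,\delta)\cup[g\pm D\delta e_1,\,g\pm\rho e_1].
\]
The piece $G_0$ belongs to the owner, and $G_\pm$ belong to the two inputs. The pieces are at mutual distance at least $(D-1)\delta$.

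The fuse $K_v$ is the union of $v+\Gamma$ and of the six pieces that belong to $v$. Any two of its points are joined inside it by a path of bounded length. Let $W_v$ be the closed $r$-neighbourhood of $K_v$, with $r$ to be chosen.

If we remove the open balls of radius $\rho/4$ around the centres of the gates, what is left of the fuses does not depend on the sizes. It consists of pairwise disjoint integer translates of one compact set. Fix $\rho_0\le\rho/16$ such that these translates are at mutual distance at least $4\rho_0$. If $r\le\rho_0$, it follows that
\begin{equation}\label{eq:sep}
\begin{gathered}
\text{if $x\in W_v$ and $B(x,\rho_0)$ meets $W_w$ for some $w\ne v$,}\\
\text{then $B(x,2\rho_0)$ lies in the interior of a cell.}
\end{gathered}
\end{equation}
Indeed, $K_v$ and $K_w$ then have points within $2\rho_0$ of $x$ and within $3\rho_0$ of each other, so one of these points is within $\rho/4$ of a centre. Fix also $R_0\ge\sqrt d$ such that $W_v\subset B(v,R_0)$ for all sizes and all $r\le\rho_0$. Put $C_1=2\rho_0+2R_0$.

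We choose the remaining parameters in the following order.
\begin{enumerate}
\item Take $b>0$ so small that $b\sqrt d\,(M+1)\le1$, $e^{MC_1b}\le1+\mu$, and
\begin{equation}\label{eq:b}
2d\sum_{k\ge1}\exp\Big\{k\Big(MC_1b-\frac{\rho_0^2}{4dC_1b}\Big)\Big\}\le\mu .
\end{equation}
\item Take $\ds$ so small that $\tau:=c_0\ds^2\le b/5$. Put $\kappa=(m+1)/c_0$, so that $(m+1)\ds^2=\kappa\tau$.
\item Define $\df$ by $\tf:=(m+1)\df^2=\tau/(100J)$. Put $\eta=1/(800\kappa J)$; this is the value used in Section \ref{sec:umb}.
\item Take $r\le\min\{\rho_0,\,r_0\df,\,(D-1)\df/4\}$ so small that
\begin{equation}\label{eq:ball}
\Big(\frac{\df+r}{D\df-r}\Big)^{d-2}\le\alpha+\mu
\end{equation}
and
\begin{equation}\label{eq:seg}
\bP_x(Z\text{ hits the $r$-neighbourhood of }\Sigma)\le\mu/2
\end{equation}
for every segment $\Sigma$ of length in $[\rho/2,\rho]$ and every $x$ with $\dist(x,\Sigma)\ge(D-1)\df/2$.
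\item Take $\Lambda$ as large as required in Proposition \ref{prop:burn}.
\end{enumerate}
To see that \eqref{eq:seg} can be achieved, consider the positive superharmonic function $y\mapsto\int_\Sigma|y-z|^{2-d}\,dz$. At $x$ it is bounded independently of $r$. On the $r$-neighbourhood of $\Sigma$ it is at least $\int_0^{\rho/4}(r+s)^{2-d}ds$, which tends to infinity as $r\to0$. The hitting probability is at most the ratio of these two quantities.

By \eqref{eq:sep} and the choice of $r$, the sets $W_v$ are pairwise disjoint. Let $K=\bigcup_vK_v$, and let $\zeta$ be a smooth probability density supported in $B(0,r/4)$. Define
\[
\tilde a=1+(\Lambda-1)\,\zeta*\one_{\{\dist(\cdot,K)\le3r/4\}} .
\]
Then $\tilde a=\Lambda$ within distance $r/2$ of $K$, and $\tilde a=1$ outside $\bigcup_vW_v$. The environment is
\[
a(x)=\tilde a(x+\xi),
\]
where $\xi$ is uniform on $[0,1)^d$ and independent of the umbrellas. The field $\tilde a$ is an equivariant function of i.i.d.\ variables, so it is stationary and ergodic under $\Z^d$. Hence $a$ is stationary and ergodic under $\R^d$.

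\subsection{The solution follows the gates}
In this subsection and the next, $u$ is any solution of \eqref{eq:rd} with coefficient $\tilde a$, with values in $[0,1]$ and initial datum $u_0$. All statements hold for every labelling of the sites, with constants that do not depend on it.

We say that $v$ \emph{burns from time $t$} if $u\ge\beta'$ on $[t,\infty)\times K_v$.

\begin{prop}\label{prop:burn}
If $\Lambda$ is large enough, the following statements hold.
\begin{itemize}
\item[(i)] If $u(t,\cdot)\ge\beta$ on $B(y,r/2)$ for some $y\in K_v$, then $v$ burns from time $t+\df^2$.
\item[(ii)] If both inputs of one of the gates of $v$ burn from time $t$, then $v$ burns from time $t+(m+1)\delta_v^2$.
\item[(iii)] For every $\gamma>0$ there is $T$ such that, if all sites in $B(x,T)$ burn from time $t$, then $u(t',x)\ge1-\gamma$ for all $t'\ge t+T$.
\end{itemize}
\end{prop}

\begin{proof}
(i) Suppose that $R_2/\sqrt\Lambda\le r/2$. Lemma \ref{lem:local} applies to the function $(s,x)\mapsto u(t+s/\Lambda,\,y+x/\sqrt\Lambda)$. It shows that $u\ge\beta'$ on $B(y,2R_1/\sqrt\Lambda)$ at all times after $t+t_1/\Lambda$. We can then repeat the argument at any point of $K_v$ within distance $R_1/\sqrt\Lambda$ of $y$. Every point of $K_v$ is reached in $O(\sqrt\Lambda)$ such steps. The total time is $O(\Lambda^{-1/2})$, which is at most $\df^2$ for large $\Lambda$.

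(ii) Let $g$ be the centre of the gate, and put $t'=t+m\delta_v^2$. Since $f\ge0$, the process $u(t'-s,Z_s)$ is a supermartingale. Stop it when $Z$ hits one of the two balls of the gate, or at $s=m\delta_v^2$. By \eqref{eq:two} and Brownian scaling, $u(t',\cdot)\ge\beta$ on $B(g,r_0\delta_v)$. Since $g\in K_v$ and $r\le r_0\delta_v$, part (i) applies.

(iii) Every point is within a bounded distance of a ball of radius $\df$ contained in $K$. So, from any starting point, $Z$ hits $K$ within unit time with probability bounded below. Hence there are $T_1,T_2$ such that, with probability at least $\beta/\beta'$, it hits $K$ by time $T_1$ and before moving a distance $T_2$. If $T\ge R_0+R_1+T_2$, the supermartingale argument gives $u(t'',\cdot)\ge\beta$ on $B(x,R_1)$ for all $t''\ge t+T_1$. As $\tilde a\ge1$, the claim follows from Lemma \ref{lem:AW} and comparison, after increasing $T$.
\end{proof}

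The converse bound is the main step. It has to exclude ignition by a single input, ignition backwards through a gate, and ignition by heat arriving from far away. We call $S:\Z^d\to\R$ a \emph{schedule} if
\begin{itemize}
\item[(S1)] the set $\{S>0\}$ is finite;
\item[(S2)] $|S(v)-S(w)|\le b|v-w|$ for all $v,w$;
\item[(S3)] if $S(v)>0$, then $\max_\pm S(v^{s,\pm})\ge S(v)-\tau\one_{\{v\text{ slow}\}}$ for both values of $s$;
\item[(S4)] if $S(v)>0$, then $\dist(v,\supp u_0)\ge2R_0+S(v)/b$.
\end{itemize}

\begin{prop}\label{prop:wait}
Let $S$ be a schedule and $0<t\le S(v)$. Then $u(t,\cdot)<\theta$ on $W_v$, and
\begin{equation}\label{eq:cold}
u(t,x)\le2d\,e^{2R_0}\,e^{-(S(v)-t)}\qquad\text{for all }x\in B(v,R_0).
\end{equation}
\end{prop}

\begin{proof}
Let $\mathcal W$ be the union of the sets $[0,S(w)]\times W_w$ over the sites with $S(w)>0$. It is compact by (S1). By (S4), $u$ is continuous on $\mathcal W$ and vanishes there at time $0$.

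We first derive a bound on $u(t,x)$, for $0<t\le S(v)$ and $x\in B(v,R_0)$, under the assumption that
\begin{equation}\label{eq:sofar}
u<\theta\text{ at all points of $\mathcal W$ with time coordinate less than }t .
\end{equation}
Start $Z$ at $x$, and put
\[
\sigma=t\wedge\inf\{s\ge0:\ Z_s\in W_w\text{ for some $w$ with }S(w)<t-s\}.
\]
Let $0<s<\sigma$. Either $Z_s$ lies in no $W_w$, and then $\tilde a(Z_s)=1$. Or $(t-s,Z_s)\in\mathcal W$, and then $f(u)$ vanishes at this point by \eqref{eq:sofar}. In both cases $\tilde af(u)\le Mu$ at $(t-s,Z_s)$. By It\^o's formula, $e^{Ms}u(t-s,Z_s)$ is a submartingale up to time $\sigma$. Therefore
\begin{equation}\label{eq:FK}
u(t,x)\le\bE_x[e^{M\sigma};H],\qquad H=\{\sigma<t\}\cup\{Z_t\in\supp u_0\}.
\end{equation}

If $\sigma<t$, then $Z_\sigma$ lies in $W_w$ for a unique site $w$, and
\begin{equation}\label{eq:witness}
S(w)\le t-\sigma,\qquad S(w)<t .
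\end{equation}
In particular $w\ne v$. By (S2) when $\sigma<t$, and by (S4) when $\sigma=t$, we have on $H$
\begin{equation}\label{eq:far}
|Z_\sigma-x|\ge\frac{S(v)-t+\sigma}b-2R_0 .
\end{equation}

Now suppose that $u\ge\theta$ somewhere on $\mathcal W$. Choose such a point $(t,x)$ with minimal $t$, say $x\in W_v$ and $0<t\le S(v)$. Then \eqref{eq:sofar} holds. We show that the right side of \eqref{eq:FK} is less than $\theta$, which is a contradiction. Put $Y=\max_{s\le\sigma}|Z_s-x|$. By \eqref{eq:far}, $\sigma\le b(Y+2R_0)$ on $H$.

Consider first the paths with $Y\ge\rho_0$. If $k\rho_0\le Y<(k+1)\rho_0$ for some $k\ge1$, then $\sigma\le kC_1b$ on $H$. We use the standard bound
\[
\bP_0\Big(\max_{s\le t'}|Z_s|\ge y\Big)\le2d\,e^{-y^2/(4dt')}
\]
with $t'=kC_1b$ and $y=k\rho_0$. Together with \eqref{eq:b}, it gives
\begin{equation}\label{eq:long}
\bE_x[e^{M\sigma};H,\ Y\ge\rho_0]\le\mu .
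\end{equation}

On $H\cap\{Y<\rho_0\}$ we have $\sigma<t$ by (S4), and $e^{M\sigma}\le e^{MC_1b}\le1+\mu$. If this event is not empty, then by \eqref{eq:sep} the ball $B(x,2\rho_0)$ lies inside the cell of some gate. Let $\delta$ be its size. The point $x$ is within $r$ of the piece of this gate that belongs to $v$. On the event, $Z_\sigma$ is within $r$ of one of the other two pieces. We bound the probabilities of the different ways in which this can happen.
\begin{itemize}
\item The other two pieces contain one segment each, at distance at least $(D-1)\delta-r$ from $x$. By \eqref{eq:seg}, $Z$ comes within $r$ of one of these segments with probability at most $\mu$.
\item If $v$ owns the gate, the other two pieces contain two balls. By (S3), one of them belongs to an input $w$ with $S(w)\ge S(v)-\tau\one_{\{v\text{ slow}\}}$. Suppose that $Z_\sigma$ is within $r$ of this ball. Then \eqref{eq:witness} gives $\sigma\le\tau\one_{\{v\text{ slow}\}}$, while
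\[
|Z_\sigma-x|\ge(D-1)\delta-2r\ge(D-1)\delta/2 .
\]
This is impossible if $v$ is fast. If $v$ is slow, then $\tau=c_0\delta^2$, and the probability is at most $\mu$ by \eqref{eq:c0} and scaling.
\item Whether $v$ is the owner or an input of the gate, exactly one ball remains to be considered. Its centre is at distance at least $D\delta-r$ from $x$. Since $\delta\ge\df$, \eqref{eq:ball} shows that $Z$ ever comes within $r$ of this ball with probability at most $\alpha+\mu$.
\end{itemize}
Combining these bounds with \eqref{eq:FK} and \eqref{eq:long}, we obtain
\[
u(t,x)\le\mu+(1+\mu)(\alpha+3\mu)\le\alpha+5\mu<\theta .
\]
This contradiction proves that $u<\theta$ on $\mathcal W$.

Consequently \eqref{eq:sofar}, \eqref{eq:FK} and \eqref{eq:far} hold for all $0<t\le S(v)$ and $x\in B(v,R_0)$. Optional stopping for the $2d$ martingales $\exp\{\pm e_i\cdot(Z_s-x)-s\}$ gives
\[
\bE_x\exp\big\{|Z_\sigma-x|/\sqrt d-\sigma\big\}\le2d .
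\]
By \eqref{eq:far} and $b\sqrt d\,(M+1)\le1$, the exponent is at least $S(v)-t+M\sigma-2R_0$ on $H$. Inserting this into \eqref{eq:FK} proves \eqref{eq:cold}.
\end{proof}

\subsection{The speed of the front}
Write $x'=(x_1,\dots,x_{d-1})$, and define the space-time region
\[
O=\Big\{(t,x):\ \frac\tau{120J}\le t\le\frac\tau{60J},\quad|x'|\le\eta,\quad\frac1{10J}\le x_d\le\frac1{10}\Big\}.
\]
In the next two propositions $\gamma>0$ is arbitrary, $y\in\R^d$, and $\nu$ is a unit vector satisfying \eqref{eq:cone}. We put $\ell(x)=\nu\cdot(x-y)$. The number $N$ is larger than a deterministic threshold, which depends on $\gamma$ but not on $y$ or $\nu$.

\begin{prop}\label{prop:slow}
If $Q(y,N)$ is slow and $u_0=0$ on $\{\ell>0\}$, then $u\le\gamma$ on $(0,y)+NO$.
\end{prop}

\begin{prop}\label{prop:fast}
If $Q(y,N)$ is fast and $u_0\ge\beta$ on $\{x:\ell(x)\le-\eta N,\ \|x-y\|_\infty\le2N\}$, then $u\ge1-\gamma$ on $(0,y)+NO$.
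\end{prop}

Both proofs use the function $q(v)=\|v-y\|_\infty+2\ell(v)$ to stay inside the cube. By \eqref{eq:cone}, every input $w$ of a site $v$ satisfies
\begin{equation}\label{eq:step}
\tfrac12\le\ell(v)-\ell(w)\le2,\qquad\text{and hence}\qquad q(w)\le q(v).
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:slow}]
Let $i$ be as in the definition of a slow cube. We claim that
\[
S(v)=\frac\tau2\big(\ell(v)-2R_0\big)-\tau\dist\big(v_1,\{i,i+1\}\big)-\tau\big(q(v)-N\big)_+
\]
is a schedule.

If $S(v)>0$, then $\ell(v)>0$ and $q(v)-N<\ell(v)/2$. So $v\in Q(y,N)$, which proves (S1). The Lipschitz constant of $S$ is at most $5\tau\le b$, which is (S2). If $S(v)>0$, we also have $\dist(v,\supp u_0)\ge\ell(v)\ge2R_0+2S(v)/\tau$, which implies (S4).

For (S3), let $S(v)>0$ and fix $s$. When we pass from $v$ to an input, \eqref{eq:step} shows that the first term of $S$ decreases by at most $\tau$, and that the third does not decrease. If $v_1\notin\{i,i+1\}$, choose the input $v^{s,\pm}$ whose first coordinate is closer to $\{i,i+1\}$. The second term then increases by $\tau$, so $S$ does not decrease. If $v_1\in\{i,i+1\}$, then $v$ is slow. In this case choose the input whose first coordinate is the other element of $\{i,i+1\}$. The second term is unchanged, so $S$ decreases by at most $\tau$. This proves the claim.

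Let $(t,x)\in(0,y)+NO$, and let $v$ be a site nearest to $x$. For large $N$ we have $q(v)\le3|v-y|\le N$. Moreover,
\[
\ell(v)\ge\frac N{20J}-\eta N-\sqrt d,\qquad\dist\big(v_1,\{i,i+1\}\big)\le2\eta N+1 .
\]
Hence, for a constant $C$,
\[
S(v)\ge\tau N\Big(\frac1{40J}-3\eta\Big)-C\ge\frac{\tau N}{50J}-C .
\]
Since $t\le\tau N/(60J)$, the bound \eqref{eq:cold} gives $u(t,x)\le\gamma$ for large $N$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:fast}]
Let $j$ be as in the definition of a fast cube, and put
\[
\mathcal D=\{v\in\Z^d:\ q(v)\le N/2,\ \ \ell(v)\ge-\eta N-R_0-2\}.
\]
Since $\|v-y\|_\infty=q(v)-2\ell(v)$, we have $\mathcal D\subset Q(y,N)$ for large $N$. We claim that every $v\in\mathcal D$ burns from time
\[
S^+(v)=\tf+2\tf\big(\ell(v)+\eta N+R_0+2\big)+\kappa\tau\dist\big(v_2,\{j,j+1\}\big).
\]

If $\ell(v)\le-\eta N-R_0$, then $u_0\ge\beta$ on $W_v$, and the claim follows from Proposition \ref{prop:burn}(i). Otherwise, \eqref{eq:step} shows that all inputs of $v$ are in $\mathcal D$, with values of $\ell$ smaller by at least $1/2$. By induction we may assume the claim for them.

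If $v_2\notin\{j,j+1\}$, choose $s$ so that $v_2+s$ is closer to $\{j,j+1\}$. Both inputs of the gate $(v,s)$ then burn from time $S^+(v)-\kappa\tau$, and $(m+1)\delta_v^2\le\kappa\tau$. If $v_2\in\{j,j+1\}$, then $v$ is fast, and we choose $s$ with $v_2+s\in\{j,j+1\}$. Both inputs of this gate burn from time $S^+(v)-\tf$, and $(m+1)\delta_v^2=\tf$. In either case Proposition \ref{prop:burn}(ii) proves the claim for $v$.

Let $T$ be given by Proposition \ref{prop:burn}(iii), and let $(t,x)\in(0,y)+NO$. Every site $v\in B(x,T)$ satisfies
\[
|v-y|\le N/10+\eta N+T,\qquad\dist\big(v_2,\{j,j+1\}\big)\le2\eta N+T .
\]
For large $N$ it also satisfies $\ell(v)\ge0$ and $q(v)\le3|v-y|\le N/2$, so it lies in $\mathcal D$. By the choice of $\tf$ and $\eta$,
\[
S^+(v)\le\frac{\tf N}4+2\kappa\tau\eta N+C=\frac{\tau N}{200J}+C,
\]
where $C$ does not depend on $N$. For large $N$ this is less than $\tau N/(120J)-T\le t-T$. Proposition \ref{prop:burn}(iii) now gives $u(t,x)\ge1-\gamma$.
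\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We condition on $\xi$. If $u$ solves \eqref{eq:rd} with coefficient $a$, then $u(t,\cdot-\xi)$ solves it with coefficient $\tilde a$. We apply the preceding propositions to this translate.

(i) Take $y=\xi$ and $c=12/\tau$. For the half-space, the assumptions on $u_0$ in Propositions \ref{prop:slow} and \ref{prop:fast} hold for every $N$, because $\beta\le\theta_1$. For $t=\tau N/(120J)$ and $c\le s\le Jc$, the point $(t,ste_d)$ lies in $NO$. By Proposition \ref{prop:cubes}, almost surely $Q(\xi,N)$ is fast for infinitely many integers $N$, and slow for infinitely many. This event does not depend on $\nu$. The fast cubes give the first assertion, and the slow cubes give the second.

(ii) Let $x^*$ maximize the last coordinate on $\overline A$, and take $\nu=e_d$. Then $A\subset\{x_d\le x^*_d\}$, and the tangent plane of $\partial A$ at $x^*$ is horizontal. So for some $\lambda>0$,
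\[
\{x:\ x_d-x_d^*\le-\eta\lambda,\ \ \|x-x^*\|_\infty\le2\lambda\}\subset A .
\]
Let $O_A$ be the interior of $(0,x^*)+\lambda O$. With $y=x^*/\varepsilon+\xi$ and $N=\lambda/\varepsilon$, the assumptions on $u_0$ in both propositions hold. Thus, for any $\gamma>0$ and all small $\varepsilon$, we have $u^\varepsilon\le\gamma$ on $O_A$ if $Q(y,N)$ is slow, and $u^\varepsilon\ge1-\gamma$ on $O_A$ if it is fast. The first part of Proposition \ref{prop:cubes} gives the two lower bounds on probabilities. Its second part, applied along $\varepsilon=1/n$, gives the almost sure statements.
\end{proof}

\end{document}
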